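\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Simple lengths of quasi-Fuchsian manifolds]{Quasi-Fuchsian manifolds are determined\\ by their unmarked simple lengths}
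\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Curves on surfaces, quasi-Fuchsian groups, simple length spectrum}

\begin{abstract}
We prove that a quasi-Fuchsian $3$-manifold is determined up to isometry by the set of lengths of those closed geodesics that represent simple curves on the underlying closed surface. No marking, multiplicities, rotation angles or genericity assumptions are needed. The main tool is a Diophantine estimate for the slopes of the length function at pants decompositions, obtained from the asymptotics of Dehn twists.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$. A representation $\rho:\pi_1S\to\PSL(2,\bC)$ is \emph{quasi-Fuchsian} if it is a quasiconformal deformation of a Fuchsian one. Each essential closed curve $\gamma$ on $S$ is then represented by a closed geodesic in $M_\rho=\bH^3/\rho(\pi_1S)$, of length $\ell_\rho(\gamma)$. The \emph{simple length set}
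\[
\cL(\rho)=\{\ell_\rho(\gamma):\gamma\text{ is an essential simple closed curve on }S\}\subset\bR
\]
depends only on the isometry class of $M_\rho$. We ask whether it determines $M_\rho$.

If one records which curve has which length, the answer is yes, by a theorem of Bridgeman--Canary \cite{BC}. Without this marking, the question has been studied for Fuchsian groups:
\begin{enumerate}
\item[(i)] The lengths of \emph{all} closed geodesics determine a generic hyperbolic surface \cite{Wolpert}, but not every one \cite{Vigneras,Sunada}.
\item[(ii)] McShane--Parlier \cite{MP} asked whether the simple lengths determine the surface. Maungchang \cite{Maungchang} and Aougab--Lahn--Loving--Miller \cite{ALLM} showed that they generically distinguish various pairs of covers.
\item[(iii)] Baik--Choi--Kim \cite{BCK} proved that the simple length spectrum determines a generic hyperbolic surface. See also \cite{BLS}.
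\end{enumerate}
We answer the question for all quasi-Fuchsian manifolds.

\begin{theorem}\label{thm:main}
Let $\rho$ and $\rho'$ be quasi-Fuchsian representations of closed surfaces $S$ and $S'$ of genera $g\ge g'\ge2$. If all but finitely many elements of $\cL(\rho)$ belong to $\cL(\rho')$, then $g=g'$ and $M_\rho$ is isometric to $M_{\rho'}$.

In particular, quasi-Fuchsian manifolds with the same simple length set are isometric.
\end{theorem}

\begin{remark}
The isometry may reverse orientation, since $\cL(\rho)=\cL(\bar\rho)$. Fuchsian groups are a special case of the theorem. For them, length is a convex function of train track weights, so its corners all have the same sign. In $\bH^3$ the corners have no preferred sign, and may vanish or cancel. The proof therefore uses no convexity.
\end{remark}

Put $r=3g-3$ and $d=2r$. Fix a pants decomposition $P=\{\gamma_1,\dots,\gamma_r\}$ of $S$ whose dual graph is a cycle of length $2g-2$ with opposite vertices joined. This is the theta graph if $g=2$ and $K_4$ if $g=3$, and it is simple and triangle-free if $g\ge4$.

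We represent mapping classes by automorphisms $\varphi$ of $\pi_1S$, and write $|\varphi|$ for the largest word length of the image of a generator. On curves that twist many times around $P$, the function $\ell_{\rho\varphi}$ is close to a linear form $a_\varphi$ in the Dehn--Thurston coordinates (Lemma~\ref{lem:twist}). We call $a_\varphi$ the \emph{slope} at $P$. The first ingredient of the proof is that the slope can be made far from rational at little cost.

\begin{proposition}\label{prop:slope}
There is $C=C(\rho)$ such that for every large $s$ some mapping class $\varphi$ with $|\varphi|\le s^C$ satisfies
\[
|a_\varphi(\omega)|\ge \exp(-s^C)\qquad\text{for all }\omega\in\bZ^d\text{ with }0<|\omega|\le e^s .
\]
\end{proposition}

This will force an orbit of a multitwist on $S$ to share many lengths with an orbit of a multitwist on $S'$. The second ingredient recovers the manifold from one such orbit.

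Let $\beta$ be a simple closed curve that crosses every component of a multicurve, and choose a left or right Dehn twist $T_i$ about the $i$-th component. A lift of $\beta$ crosses a sequence of lifts of the components, with labels $i(\nu)$, $\nu\in\bZ$. Let $\nu=1,\dots,p$ be one period. The $\rho$-images of their stabilizers have generators $\alpha_\nu$, pointing in the direction of twisting, such that $\rho(\prod T_i^{n_i}(\beta))$ is conjugate to $\alpha_1^{n_{i(1)}}\cdots\alpha_p^{n_{i(p)}}\rho(\beta)$. Let $E_\nu(y)$ be the translation by complex distance $y$ along the oriented axis of $\alpha_\nu$. The \emph{trace polynomial}, defined up to sign, is
\[
\tau(y)=\tr\big(E_1(y_{i(1)})\cdots E_p(y_{i(p)})\,\rho(\beta)\big).
\]
It is a Laurent polynomial in the $e^{y_i/2}$. Replacing $\beta$ by $T_i(\beta)$ shifts $y_i$ by the complex length of the $i$-th component.

Call a simple closed curve on $S$ \emph{standard} if it crosses each $\gamma_i$ twice and, when $g=2$, meets these curves in the cyclic order $1,2,3,1,2,3$. We write $\ii(\cdot,\cdot)$ for geometric intersection number.

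\begin{proposition}\label{prop:trace}
Let $\tau$ be the trace polynomial of $(\rho,P,\beta)$, with $\beta$ standard and all twists to the left. Let $\tau'$ be that of $(\rho',P',\beta')$, where $P'=\{\gamma_i'\}$ is a pants decomposition of a surface of genus $g$, each $m_i'=\ii(\beta',\gamma_i')$ is positive, and the twists have arbitrary directions. If
\[
\tau(y_1,\dots,y_r)=\pm\tau'(2y_1/m_1',\dots,2y_r/m_r')\qquad\text{for all }y\in\bR^r,
\]
then the images of $\rho$ and $\rho'$ are conjugate subgroups of $\PSL(2,\bC)$.
\end{proposition}

\begin{remark}
The corners of the length function on a punctured torus were studied by McShane--Rivin \cite{MR}. Hines \cite{Hines} and Gaster \cite{Gaster} computed their slopes from the asymptotics of Dehn twists, and Lemma~\ref{lem:twist} is a version of that computation with one more term. Top terms of trace polynomials in Dehn--Thurston coordinates were studied by Maloni--Series \cite{MS}. The polynomial count in Lemma~\ref{lem:linear} rests on the idea of Birman--Series \cite{BS}.
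\end{remark}

We use throughout that orbit maps are quasi-isometric embeddings, so the following is not settled here.

\begin{problem}
Does Theorem~\ref{thm:main} hold for Kleinian surface groups with degenerate ends?
\end{problem}

\section{Hyperbolic geometry of simple curves in a quasi-Fuchsian manifold}

Positive constants $C,c$ depend only on $\rho$, $\rho'$ and fixed choices, and may change from line to line.

The orbit map of $\rho$ is a quasi-isometric embedding, and extends to a bi-H\"older embedding of the circle at infinity. So lengths are bounded below and are comparable with lengths on a fixed hyperbolic surface. Elements of word length at most $R$ have matrix entries at most $e^{CR}$, and distinct fixed points of such elements are at least $e^{-CR}$ apart. We extend length additively to multicurves.

We use Dehn--Thurston coordinates on the cone $\cC\subset\bR^d$ of one standard train track \cite{PH}. A point $(m,t)$ lies in $\cC$ if $t_i\ge0$ for all $i$, and $(m_i+m_j-m_k)/2\ge0$ whenever $\gamma_i,\gamma_j,\gamma_k$ bound a pair of pants. If all these numbers are integers, we get a multicurve as follows. In each pair of pants, join $\gamma_i$ to $\gamma_j$ by a \emph{band} of $(m_i+m_j-m_k)/2$ parallel arcs. On each side of an annulus around $\gamma_i$, number the endpoints $0,\dots,m_i-1$, starting at the edge of one of the two bands. Join endpoint $u$ on the first side to endpoint $u+t_i \bmod m_i$ on the second, with winding number $\lfloor (u+t_i)/m_i\rfloor$. If $m_i=0$, take $t_i$ copies of $\gamma_i$.

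Directions are chosen so that the left twist $T_i$ adds $m_i$ to $t_i$, and we put $T=T_1\cdots T_r$. The components of a multicurve in $\cC$ lie in $\cC$. Their coordinates add, and distinct components are linearly independent.

There is a standard curve in $\cC$. Indeed, take all $m_i=2$. If the two strands through an annulus belong to different components, adding $1$ to $t_i$ merges them. When this is no longer possible, the multicurve is connected. For $g=2$, choose instead the parities of the $t_i$ so that any three consecutive crossings have distinct labels.

We need three facts about measured laminations; see \cite{FLP,PH} and \cite[Prop.~3.4]{FM}.
\begin{enumerate}
\item[(M1)] Mapping classes act by rational piecewise linear maps, and every orbit is projectively dense.
\item[(M2)] Intersection numbers with a suitable finite set of curves give a homogeneous piecewise linear embedding of the space of measured laminations. It is therefore bi-Lipschitz with respect to train track coordinates.
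\item[(M3)] If $f=\prod T_c^{e_c}$ is a product of positive powers of left twists about disjoint curves $c$, then for all multicurves $x,x'$,
\[
\Big|\ii(fx,x')-\sum_c e_c\,\ii(x,c)\,\ii(c,x')\Big|\le \ii(x,x').
\]
\end{enumerate}

\begin{lemma}\label{lem:twist}
Let $|\varphi|\le R$. There is a linear form $a_\varphi$ on $\bR^d$ such that, if $v=(m,t)\in\cC$ is a multicurve with $t_j\ge nm_j$ for all $j$, and $n\ge C(R+\log|v|)$, then
\begin{equation}\label{eq:first}
|\ell_{\rho\varphi}(v)-a_\varphi(v)|\le e^{-cn}.
\end{equation}
If moreover $t_j\ge n'm_j$ for all $j\neq i$, where $n'\ge n$, then
\begin{equation}\label{eq:second}
|\ell_{\rho\varphi}(v)-a_\varphi(v)-F_i(v)|\le e^{-cn'},\qquad
F_i(v)=2\int_0^{m_i}\log\Big|1-\frac{p(u)}{q(u+t_i)}\Big|\,du .
\end{equation}
Here $p$ and $q$ are step functions. Let $x,x'$ be the widths of the first bands on the two sides of $\gamma_i$, let $L_i$ be the complex length of $\rho\varphi(\gamma_i)$, and put $\Lambda=e^{L_i}$. Then $p$ equals $p_0$ on $[0,x)$ and $p_1$ on $[x,m_i)$, while $q$ equals $q_0$ on $[0,x')$ and $q_1$ on $[x',m_i)$ and satisfies $q(u+m_i)=\Lambda q(u)$. The numbers $p_0,p_1,q_0,q_1$ do not depend on $v$ and have moduli in $[e^{-CR},e^{CR}]$.
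\end{lemma}

\begin{proof}
For each $j$ choose an eigenbasis $(\xi^+,\xi^-)$ of $\rho\varphi(\gamma_j)$ with determinant $1$ and entries at most $e^{CR}$. For a passage across $\gamma_j$ in the reverse direction, use $(\xi^-,-\xi^+)$. The holonomy of a component of $v$ not in $P$ is then an alternating product of two kinds of matrices.

A passage across $\gamma_j$ with winding number $w$ gives $\mathrm{diag}(e^{wL_j/2},e^{-wL_j/2})$. A passage along a band gives a change of basis $B$ that depends only on the band, and is transposed when the direction is reversed. The entries of $B$ are determinants of eigenvectors for distinct fixed points of elements of word length $O(R)$. So their moduli lie in $[e^{-CR},e^{CR}]$.

Expand the trace by choosing one entry of each diagonal matrix. The leading term chooses the first entry every time. The winding numbers at $\gamma_j$ sum to $t_j$. Hence twice the logarithm of the modulus of the leading term, summed over components, is the linear form
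\[
a_\varphi(v)=\sum_j t_j\,\mathrm{Re}\,L_j+2\sum_{\text{bands}}(\text{width})\log|B_{11}|.
\]
This formula is exact for components in $P$.

Each choice of a second entry multiplies the modulus of a term by at most $e^{CR-cw}$. Also, length equals $2\log|\tr|+O(|\tr|^{-2})$. This proves \eqref{eq:first}.

For \eqref{eq:second}, keep the terms in which second entries are chosen only at passages across $\gamma_i$. No two such passages are consecutive. So these terms sum to the leading term times
\[
\prod\Big(1+\Lambda^{-w}\,\frac{B_{12}}{B_{11}}\,\frac{B'_{21}}{B'_{11}}\Big),
\]
where the product is over these passages, and $B,B'$ belong to the bands on the first and second sides. This gives $F_i$. The remaining terms and the error $|\tr|^{-2}$ contribute $O(|v|e^{CR-cn'})$.
\end{proof}

On $S'$, fix finitely many birecurrent train tracks that together carry all simple closed curves \cite{PH}. We identify a carried multicurve with its weight vector. For each track, these vectors span a space of dimension at most $6g'-6$.

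\begin{lemma}\label{lem:linear}
For every $n\ge2$, the simple closed curves on $S'$ can be divided into at most $n^C$ classes with the following property. The curves $w$ of a class are carried by one track, and there is a linear form $b$ such that they all satisfy $|\ell_{\rho'}(w)-b(w)|\le C|w|e^{-cn}$.
\end{lemma}

\begin{proof}
Map the lifted switches of a track equivariantly to $\bH^3$. Train paths lift to uniform quasi-geodesics, so a lift of $w$ gives a uniform quasi-geodesic $(o_j)$ in $\bH^3$. The length of $w$ is the sum over one period of the Busemann increments
\[
\lim_{k\to\infty}\big(\mathrm{dist}(o_j,o_{j+k})-\mathrm{dist}(o_{j+1},o_{j+k})\big).
\]
Stopping at $k=n$ changes each increment by $O(e^{-cn})$. Average over the two orientations of $w$. Up to the stated error, the length is then a fixed linear combination of the numbers of strands of $w$ that follow the various train paths of length $n$.

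Number the strands in each branch from left to right. At a switch, the position of a strand changes by an integral linear form in $w$ with bounded coefficients. The strands that follow a given path therefore form an intersection of $n$ intervals, whose endpoints are integral linear forms with coefficients $O(n)$. Their number is linear in $w$ once we fix the signs of all integral forms with coefficients $O(n)$. There are $n^{O(1)}$ such forms on a space of bounded dimension, and so there are $n^{O(1)}$ sign patterns.
\end{proof}

\begin{lemma}\label{lem:line}
Let $w$ and $\mu$ be multicurves carried by one of these tracks, with weights at most $R\ge 2$. There are positive integers $k_0,h\le R^C$ and a product $T'$ of powers of twists about the components of $\mu$ with the following property. For $k\ge k_0$, the multicurve $w+(k+h)\mu$ is the disjoint union of $T'(w+k\mu)$ and a fixed, possibly empty, collection of copies of components of $\mu$.
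\end{lemma}

\begin{proof}
Realize $w$ and the distinct components $c$ of $\mu$ transverse to the ties of the track, with $O(R^2)$ crossings. Take thin disjoint annuli around the curves $c$. Traveling along $c$, we see $n_+$ arcs of $w$ cross its annulus upward and $n_-$ cross it downward. Say $n_+\ge n_-$.

To obtain $w+k\mu$, put $j$ parallel cores in the annulus, where $j$ is $k$ times the multiplicity of $c$, and resolve all crossings transversely to the ties. The strands in the annulus occupy $j$ levels. At an upward crossing they all move up one level, the top strand leaves, and a new strand enters at the bottom. At a downward crossing the opposite happens. The net shift in one turn is $n_+-n_-$.

An arc that returns to the side where it entered does so within one turn. So for $j>2(n_++n_-)$ the returning arcs do not depend on $j$. If $n_+=n_-$, increasing $j$ only adds closed cores. Otherwise, increasing $j$ by $n_+-n_-$ gives each remaining arc one more full turn, which is a Dehn twist. Let $h$ be the product of the nonzero numbers $|n_+-n_-|$ over the components $c$.
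\end{proof}

\section{Slope calculations}

Here we prove Proposition~\ref{prop:slope}. The \emph{height} of a rational vector or matrix is the largest absolute value of a numerator or denominator of its entries. The following lemma removes one approximate relation.

\begin{lemma}\label{lem:step}
Let $|\varphi|\le R$, let $\omega\in\bZ^d\setminus\{0\}$, and let $n_0\ge CR$ be an integer. There is a linear form $A$ with
\[
\|A-a_\varphi\|\le e^{-cn_0},\qquad |A(\omega)|\ge \exp(-n_0^4).
\]
Moreover, for every integer $n'$ with $n_0^4\le n'\le e^{cn_0}$, there are a mapping class $\varphi^+$ with $|\varphi^+|\le CRn'$ and a matrix $W\in\GL(d,\bQ)$ of height at most $Cn'$ such that $\|a_{\varphi^+}-A\circ W\|\le e^{-cn'}$.
\end{lemma}

\begin{proof}
If $m(\omega)\neq0$, choose $i$ to maximize $|m_i(\omega)|$. Otherwise choose $i$ with $t_i(\omega)\ne0$. Where $t_i\ge CRm_i$, the function $F_i$ of \eqref{eq:second} is continuous and piecewise linear. It breaks only along the \emph{walls} $f=0$, where
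\[
f=t_i-nm_i-\lambda(m),\qquad n\in\bZ,\quad \lambda\in\{0,\,x',\,-x,\,x'-x\}.
\]
We first find walls at which the break is not too small.

Fix generic $m$ and $t_i\in(0,m_i)$, and let $G(n)$ be the value of $\partial F_i/\partial t_i$ at $t_i+nm_i$. The function $u\mapsto q(u+t_i)$ has two jumps in $(0,m_i)$. If $q^-$ and $q^+$ denote its values before and after a jump, and $p$ is evaluated at the jump, then
\[
G(n)=2\log\left|\frac{H^+(\Lambda^{-n})}{H^-(\Lambda^{-n})}\right|,\qquad H^\pm(Z)=\prod_{\text{jumps}}\Big(1-\frac{p}{q^\pm}Z\Big).
\]
The ratio $H^+/H^-$ equals $1$ at $Z=0$, and equals $\prod q^-/q^+=\Lambda^{-1}$ at $Z=\infty$. Consider
\[
\Delta(n)=|H^+(\Lambda^{-n})|^2-|H^-(\Lambda^{-n})|^2,\qquad n\in\bZ .
\]
Since $|\Lambda|\ge e^c$, we have $|\Delta(n)|\ge1$ for some negative $n$ with $|n|\le CR$. The sequence $\Delta$ satisfies the linear recurrence of order nine with roots $\Lambda^{-j}\bar\Lambda^{-k}$, $0\le j,k\le2$. Running it backward loses a factor of at most $e^{CR}$ per step. Hence $|\Delta(n)|\ge e^{-CRn_0}$ for some $n\in[n_0,n_0+8]$. For this $n$ both $H^\pm(\Lambda^{-n})$ are close to $1$, so $|G(n)|\ge e^{-CRn_0}$ as well.

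On the other hand, $|G(n_1)|\le e^{CR-cn_1}\le |G(n)|/2$ for some $n_1$ with $n<n_1\le CRn_0$. So at one of the $O(n_1)$ walls in between, $dF_i$ jumps by $\kappa f$ with $|\kappa|\ge e^{-CRn_0}$. Repeating the argument with $2n_1$ in place of $n_0$ gives a second wall $f'=0$, with jump $\kappa'f'$ and $|\kappa'|\ge e^{-CR^2n_0}$.

The numbers $f(\omega),f'(\omega)\in\frac12\bZ$ are not both zero. If $m(\omega)=0$, both equal $t_i(\omega)$. Otherwise they are different, because $|\lambda(m(\omega))|\le3|m_i(\omega)|$ while the indices $n$ of the two walls differ by more than $6$. So on one of the linear pieces adjacent to these walls, $A=a_\varphi+dF_i$ satisfies $|A(\omega)|\ge\exp(-n_0^4)$. On this piece we also have $\|dF_i\|\le e^{-cn_0}$.

The piece is $T_i^n(O)$, where $n_0-3\le n\le n_0^4$ and $O$ is one of finitely many open subcones of $\cC$ that do not depend on $\varphi$. Let $z_0=\sum_j\gamma_j$. By (M1), we can fix for each $O$ a mapping class $\psi$ and a $d$-dimensional rational cone $\cC'\subset\cC$ containing $z_0$, such that $\psi$ acts on $\cC'$ by a linear map $\Psi$ into the closure of $O$. Complete $z_0$ to a basis $z_0,v_2,\dots,v_d$ of multicurves in $\cC'$. Put
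\[
T_*=T_i^n\prod_{j\neq i}T_j^{n'},\qquad \varphi^+=\varphi T_*\psi,\qquad W=T_*\Psi .
\]
For $v=z_0$ and for $v=v_l+n'z_0$, we have $\ell_{\rho\varphi^+}(v)=\ell_{\rho\varphi}(Wv)$. By \eqref{eq:first} the left side is within $e^{-cn'}$ of $a_{\varphi^+}(v)$. By \eqref{eq:second} the right side is within $e^{-cn'}$ of $A(Wv)$. These vectors form a basis of height $O(n')$, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
We construct mapping classes $\varphi_j$, matrices $W_j\in\GL(d,\bQ)$ and numbers $s_j$, whose sizes and heights are at most $s^{O(1)}$. Start with $\varphi_0=\mathrm{id}$, $W_0=I$ and $s_0=s$. Put $b_j=a_{\varphi_j}\circ W_j^{-1}$, and let $K_j$ be the span of
\[
\{\omega\in\bZ^d:\ |\omega|\le e^{2s},\ |b_j(\omega)|\le e^{-s_j}\}.
\]
Suppose this set contains some $\omega\neq0$. Apply Lemma~\ref{lem:step} to $\varphi_j$ and the vector obtained from $W_j^{-1}\omega$ by clearing denominators. With $n_0$ a sufficiently large power of $s$, we get
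\[
\|A\circ W_j^{-1}-b_j\|\le e^{-s_j-3s},\qquad |A(W_j^{-1}\omega)|\ge e^{-s'}\quad\text{for some }s'\le s^{O(1)}.
\]
Set $s_{j+1}=s_j+s'+s^2$, $\varphi_{j+1}=\varphi^+$ and $W_{j+1}=W_jW$. Here $n'$ is a power of $s$ so large that $\|b_{j+1}-A\circ W_j^{-1}\|\le e^{-s_{j+1}-3s}$.

These estimates give $K_{j+1}\subset K_j$. Moreover $\omega\notin K_{j+1}$. Otherwise, by Cramer's rule, $\omega$ would be a combination of at most $d$ generators of $K_{j+1}$ with coefficients $e^{O(s)}$. This would contradict $|b_{j+1}(\omega)|\ge e^{-s'}/2$.

So $K_j=0$ for some $j\le d$. If $0<|\omega|\le e^s$, clearing the denominators of $W_j\omega$ gives a nonzero integral vector of norm at most $e^{2s}$. Since $a_{\varphi_j}(\omega)=b_j(W_j\omega)$, the proposition holds with $\varphi=\varphi_j$.
\end{proof}

\section{Trace calculations}\label{sec:trace}

We begin with an arbitrary trace polynomial, in which the curve crosses the $i$-th component $m_i$ times. Let $\xi_\nu^+$ and $\xi_\nu^-$ be the attracting and repelling fixed points of $\alpha_\nu$. Then $E_\nu(y)=e^{y/2}\Pi_\nu^++e^{-y/2}\Pi_\nu^-$, where $\Pi_\nu^\pm$ is the projection onto $\xi_\nu^\pm$ along $\xi_\nu^\mp$. Consecutive axes have no common endpoint. So for every vector of signs $\epsilon$, the coefficient of $\exp(\sum\epsilon_im_iy_i/2)$ in $\tau$ is nonzero. In particular, if $y$ is real with no zero coordinate, then
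\begin{equation}\label{eq:growth}
\lim_{k\to\infty}\frac1k\log|\tau(ky)|^2=\sum_i m_i|y_i| .
\end{equation}

Suppose there are at least two components. Fix $i$ and signs $\epsilon_j$ for $j\neq i$. Take the coefficient of $\exp(\sum_{j\ne i}\epsilon_jm_jy_j/2)$ in $\tau$, and divide it by its leading term as $y_i\to+\infty$. The result is a polynomial $\Theta_{i,\epsilon}$ in $e^{-y_i}$ with constant term $1$.

The projections have rank one, so $\Theta_{i,\epsilon}$ factors over the maximal runs of consecutive crossings with label $i$. Each factor depends only on the signs at the two crossings that flank the run. This has two consequences.
\begin{enumerate}
\item[(a)] If no arc of the curve joins the components $i$ and $j$, then $\Theta_{i,\epsilon}$ does not depend on $\epsilon_j$.
\item[(b)] If no arc joins the component $i$ to itself, then
\[
\Theta_{i,\epsilon}=\prod_{i(\nu)=i}\big(1-\chi_\nu(\epsilon)e^{-y_i}\big),\qquad
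\chi_\nu(\epsilon)=\xi_{\nu-1}^{-\epsilon_{i(\nu-1)}}\Big/\xi_{\nu+1}^{\epsilon_{i(\nu+1)}},
\]
where $\chi_\nu$ is computed in a coordinate with $\xi_\nu^-=0$ and $\xi_\nu^+=\infty$.
\end{enumerate}
The cross-ratio $\chi_\nu$ does not depend on the orientation of the curve. When its two flanking labels are distinct, its four values form a matrix of rank one, and changing either sign changes the value. Its \emph{mixed difference} in these two signs is
\begin{equation}\label{eq:mixed}
\pm(\xi^+_{\nu-1}-\xi^-_{\nu-1})\,(1/\xi^+_{\nu+1}-1/\xi^-_{\nu+1})\neq0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
The hypothesis says that $\Theta_{i,\epsilon}(e^{-y})=\Theta'_{i,\epsilon}(e^{-2y/m_i'})$. Let $\Sigma_i(\epsilon)=\sum_{i(\nu)=i}\chi_\nu(\epsilon)$, and define $\Sigma_i'$ likewise whenever (b) applies to $\beta'$. If neither $\Sigma_i$ nor $\Sigma_i'$ vanishes for all $\epsilon$, then each of $1$ and $2/m_i'$ is an integer multiple of the other, so $m_i'=2$.

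\smallskip
\emph{Step 1: the combinatorics when $g\ge3$.} Each $\gamma_i$ shares a pair of pants with four distinct curves, and each of them flanks exactly one of the two crossings of $\gamma_i$. So $\Sigma_i$ depends on all four signs. By (a), for each of the $3(2g-2)$ pairs $\{i,j\}$ that share a pair of pants of $P$, an arc of $\beta'$ joins $\gamma_i'$ to $\gamma_j'$.

A pair of pants of $P'$ accounts for at most three such pairs. Hence each has three distinct cuffs, joined pairwise by bands of $\beta'$, and each of the above pairs occurs in exactly one pair of pants of $P'$. An arc from a cuff to itself would cross the band between the other two cuffs, so (b) applies to $\beta'$.

Let the other cuffs have labels $j,k$ on one side of $\gamma_i'$, and $j',k'$ on the other. Each side divides the crossings of $\gamma_i'$ into two cyclic intervals. The crossings of type $(j|j')$ form the intersection of two such intervals, which has at most two components. We call these \emph{blocks}. The crossings in one block lift to strands that meet the same three consecutive lifts, so they have the same $\chi'_\nu$.

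Some type consists of exactly one block. Indeed, if $(j|j')$ has two blocks, then $(k|k')$ is empty and $(k|j')$ is a whole interval. For such a type, the mixed difference of $\Sigma_i'$ is a positive multiple of \eqref{eq:mixed}. Thus $m_i'=2$ and $\Sigma_i=\Sigma_i'$.

The nonzero mixed differences of $\Sigma_i$ tell us which pairs of labels flank the two crossings. So $\beta$ and $\beta'$ have the same cyclic sequence of labels, after possibly reversing $\beta'$. The two summands of $\Sigma_i$ involve disjoint sets of signs, so each $\chi_\nu'-\chi_\nu$ is constant. By \eqref{eq:mixed}, adding a nonzero constant to the entries of the matrix $\chi_\nu$ makes it invertible. Hence $\chi'_\nu=\chi_\nu$.

The pants of $P$ and $P'$ also have the same triples of labels. For $g\ge4$ this holds because the dual graph is triangle-free. For $g=3$, the only other possibility is that the triples of $P'$ are the four triangles of $K_4$. Now $\beta$ is a closed non-backtracking walk of length $12$ in $K_4$ that makes each turn once. It must run around a triangle, since otherwise it would have period four. Then two consecutive arcs of $\beta'$ would lie in the same pair of pants, which is impossible.

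\smallskip
\emph{Step 2: the combinatorics when $g=2$.} The hyperelliptic involution preserves every simple closed curve. It acts trivially on Teichm\"uller space, and hence, by simultaneous uniformization, on quasi-Fuchsian space. In a decomposition of theta type it exchanges the two pants. So, for $\{i,j,k\}=\{1,2,3\}$, it exchanges the crossings of the $i$-th curve of types $(j|k)$ and $(k|j)$, and preserves their cross-ratios.

Thus $\Theta_{i,\epsilon}=(1-\chi e^{-y})^2$, where $\chi$ depends on both signs. By (a), all three pairs of curves of $P'$ are joined by arcs of $\beta'$. So $P'$ is of theta type. Its two pants have the same boundary intersection numbers, so both contain three bands joining distinct cuffs, and (b) applies.

If $\gamma_i'$ had only crossings of types $(j|j)$ and $(k|k)$, then $\Theta'_{++}\Theta'_{--}=\Theta'_{+-}\Theta'_{-+}$. This fails for $\Theta$, since $\chi_{++}$ differs from $\chi_{+-}$ and $\chi_{-+}$. So both $(j|k)$ and $(k|j)$ occur. Each is then a single block, and their equal contributions give $\Sigma_i'$ a nonzero mixed difference. Hence $m_i'=2$, the curve $\beta'$ is standard, and $\chi'_\nu=\chi_\nu$. The arcs of both curves alternate between the two pants.

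\smallskip
\emph{Step 3: axes and lengths.} The four values of $\chi_\nu$ determine the oriented axes of $\alpha_{\nu-1},\alpha_\nu,\alpha_{\nu+1}$ up to a M\"obius map. Consecutive triples share four endpoints. So, after conjugating $\rho'$, the elements $\alpha_\nu$ and $\alpha_\nu'$ have the same oriented axis for every $\nu\in\bZ$.

Consider a pair of pants, say with labels $1,2,3$, and coherently oriented boundary elements with $x_1x_2x_3=1$ in $\PSL(2,\bC)$. Write $x_i=\pm(\cosh h_i+e_i\sinh h_i)$, with $e_i$ traceless, $e_i^2=I$ and $\mathrm{Re}\,h_i>0$. Taking the traceless part of $x_1x_2$ shows that $e_3$ is proportional to
\begin{equation}\label{eq:third}
e_1\coth h_2+e_2\coth h_1+\tfrac12[e_1,e_2].
\end{equation}
Since $x_1$ and $x_2$ have no common fixed point, $e_1,e_2,[e_1,e_2]$ are linearly independent. Hence so are $e_1,e_2,e_3$.

If the arc between the crossings $\nu$ and $\nu+1$ joins the cuffs $i$ and $j$, then $(\alpha_\nu^{-1},\alpha_{\nu+1})$ is conjugate to $(x_i,x_j)$. The same holds for $\rho'$, with exponents $\eta_i,\eta_j=\pm1$ that record the directions of the twists. Therefore $\tr(e_i'e_j')=\eta_i\eta_j\tr(e_ie_j)$ for all $i,j$.

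The orthogonal group of the trace form is $\pm\mathrm{Ad}\,\PSL(2,\bC)$. So the triple $(e'_i)$ is conjugate to $\pm(\eta_ie_i)$. By \eqref{eq:third}, the three axes determine $x_1$ and $x_2$. Hence the triple $(x_i')$ is conjugate to $(x_i)$, and $\eta_1=\eta_2=\eta_3$. It follows that all $\eta_i$ agree and that corresponding cuffs have the same complex length. Thus $\alpha'_\nu=\alpha_\nu$ for all $\nu$.

\smallskip
\emph{Step 4: the groups.} Let $\Gamma$ and $\Gamma'$ be the images of $\rho$ and $\rho'$. In both groups, the lifted pair of pants between the crossings $\nu$ and $\nu+1$ has stabilizer $\Gamma_\nu=\langle\alpha_\nu,\alpha_{\nu+1}\rangle$, with the same three labeled and oriented boundary classes.

By Steps 1 and 2, the $\nu$-th and $\nu'$-th lifted pants are in the same $\Gamma$-orbit if and only if they are in the same $\Gamma'$-orbit. Suppose $f\in\Gamma$ and $f'\in\Gamma'$ carry the first to the second. Then $f^{-1}f'$ normalizes $\Gamma_\nu$ and acts trivially on its homology. By Nielsen's theorem, such an automorphism of a free group of rank two is inner. As $\Gamma_\nu$ has trivial centralizer, $f'\in f\Gamma_\nu$.

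So $\Gamma$ and $\Gamma'$ have the same elements carrying one of these lifted pants to another. The lifted pants form a line in the dual tree that meets every orbit of edges, so these elements generate both groups. Hence $\Gamma=\Gamma'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We need an elementary uniform substitute for the Skolem--Mahler--Lech theorem.

\begin{lemma}\label{lem:density}
For each $p$ there is $C$ with the following property. Let $\Phi$ be a Laurent polynomial in $p$ variables with exponents at most $D\ge2$ in absolute value, and let $\zeta\in(\bC^*)^p$. Suppose $\Phi(\zeta^k)=0$ for all $k$ in a set $\cK$ of density at least $1/D$ in an interval of at least $D^C$ integers. Then there are $k_0\in\cK$ and $h\ge1$ such that $\Phi(\zeta^k)=0$ for all $k\in k_0+h\bZ$.
\end{lemma}

\begin{proof}
Suppose an irreducible variety $Z\subset\{\Phi=0\}$ of degree at most $D_1$ contains $\zeta^k$ for a set of $k\in\cK$ of density at least $1/D_1$. Some component of $\{\Phi=0\}$ does so with $D_1=D^{O(1)}$. Looking at the gaps between consecutive such $k$, we find $h\le4D_1$ such that $\zeta^k\in Z\cap\zeta^{-h}Z$ for a subset of density at least $1/(16D_1^2)$.

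If $\zeta^hZ=Z$, we are done; this is always the case when $Z$ is a point. Otherwise, by B\'ezout's inequality, the components of $Z\cap\zeta^{-h}Z$ have total degree at most $D_1^2$. One of them can replace $Z$, with $16D_1^4$ in place of $D_1$. The dimension drops, so this happens at most $p$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be large. Call a quantity \emph{small} if it is at most $(\log N)^{C}$, and a set \emph{dense} if the reciprocal of its density is small, with $C$ independent of $N$.

Apply Proposition~\ref{prop:slope} with $s=C_0\log N$, where $C_0$ is large in terms of $g$. We obtain $\varphi$ with $|\varphi|$ small, and a small $\sigma\ge2s$, such that $a=a_\varphi$ satisfies
\begin{equation}\label{eq:dioph}
|a(\omega)|\ge e^{-\sigma}\qquad\text{for all }\omega\in\bZ^d\text{ with }0<|\omega|\le N^{C_0}.
\end{equation}
By Lemma~\ref{lem:twist}, there is a small $n$ such that
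\begin{equation}\label{eq:approx}
|\ell_{\rho\varphi}(v)-a(v)|\le e^{-2\sigma}\qquad\text{for all multicurves }v\in T^n\cC\text{ with }|v|\le N^2.
\end{equation}
By Lemma~\ref{lem:linear}, the curves on $S'$ with $|w|\le N^2$ fall into a small number $B$ of classes, on each of which $\ell_{\rho'}$ is within $e^{-2\sigma}$ of a linear form.

\smallskip
\emph{Step 1: twist orbits in many directions.} Fix a standard curve $\beta$, and put $z=2\sum\gamma_i$. Fix a basis $e_1,\dots,e_d$ of multicurves in the interior of $\cC$, and let $c_j=\sum_l j^le_l$ for $1\le j\le dB$. Any $d$ of the $c_j$ are linearly independent.

Every component $c$ of $c_j$ crosses $z$. Let $f_j$ be the product of the left twists about these components, with exponents $Q_j\cdot(\text{multiplicity of }c)/\ii(z,c)$. Here $Q_j$ is a small positive integer that makes the exponents integral. By (M2) and (M3),
\[
f_jz=Q_jc_j+O(1).
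\]
Taking each $Q_j$ larger than a suitable power of $\log N$, we ensure that $f_jz$ lies well inside $\cC$, and that any $d$ of the vectors $z_j=T^nf_jz$ are independent. Their norms are small.

For $N\le k\le2N$, consider the simple closed curve $v_j(k)=T^nf_jT^k\beta$. By (M2) and (M3) again, it lies in $T^n\cC$, and $v_j(k)-kz_j$ has small norm. With boundedly many exceptions, there is a simple closed curve $w_j(k)$ on $S'$ with
\[
\ell_{\rho'}(w_j(k))=\ell_{\rho\varphi}(v_j(k)).
\]
The ratio $|w_j(k)|/N$ is small. For each $j$, choose a dense set $\cK_j\subset[N,2N]$ on which both $v_j(k)-kz_j$ and the class of $w_j(k)$ are constant. Some class is used by $d$ values of $j$, say $j=1,\dots,d$. Let $b$ be its linear form.

\smallskip
\emph{Step 2: the matching is linear.} Let $\cV$ be the rational span of the pairs $(v,w)=(v_j(k),w_j(k))$ with $j\le d$ and $k\in\cK_j$. Each pair satisfies $|a(v)-b(w)|\le2e^{-2\sigma}$.

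Suppose $\cV$ contains a nonzero vector $(\omega,0)$. By Cramer's rule, we may take it to be an integral combination of boundedly many pairs, with $|\omega|$ and the sum of the absolute values of the coefficients at most $N^{C_0}$. Then $|a(\omega)|\le2N^{C_0}e^{-2\sigma}$, contrary to \eqref{eq:dioph}.

So $\cV$ projects injectively to the second factor, and $\dim\cV\le6g'-6\le d$. Its projection to the first factor contains the basis $z_1,\dots,z_d$. Therefore $g'=g$, and $\cV$ is the graph of an injective rational linear map $M$.

The set $\cK_j$ has two elements with small difference, so $Mz_j$ has small denominators. It also has two elements whose difference is at least $N/(\log N)^C$, so $Mz_j$ has small norm. The $z_j$ form a basis of small height, and hence $M$ has small height.

Thus $w_1(k)=w_0+k\mu$ for $k\in\cK_1$, where $w_0$ and $\mu=Mz_1\ne0$ have small height. These vectors are nonnegative and $k\ge N$. So $\mu\ge0$, and $w_0+k\mu\ge0$ for all $k$ beyond a small bound.

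Pass to a residue class modulo a small integer to clear denominators, apply Lemma~\ref{lem:line}, and pass to a further residue class. The extra copies in that lemma are absent, because $w_1(k)$ is connected. We obtain small integers $k_1,h$, a simple closed curve $\beta'$ and a multitwist $T'$ such that, with $\rho_1=\rho\varphi T^nf_1$,
\begin{equation}\label{eq:match}
\ell_{\rho_1}(T^{k_1+hk}\beta)=\ell_{\rho'}(T'^{\,k}\beta')
\end{equation}
for all $k$ in a dense subset $\cK$ of an interval of length about $N/h$.

Discard the twisting curves that miss $\beta'$. Let $\gamma_1',\dots,\gamma'_{r'}$ be the others, so that $r'\le r$. The numbers $m_j'=\ii(\beta',\gamma_j')$ are small.

We also note that \emph{the lengths $\ell_{\rho_1}(\gamma_i)$ satisfy no nontrivial integer relation with small coefficients.} Indeed, the curves $T^nf_1\gamma_i$ are the components of $z_1$, so they are independent vectors of small norm in $T^n\cC$. A relation would contradict \eqref{eq:dioph} and \eqref{eq:approx}.

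\smallskip
\emph{Step 3: from integral twists to real twists.} Let $\tau$ and $\tau'$ be the trace polynomials of $T^{k_1}\beta$ under $\rho_1$ and of $\beta'$ under $\rho'$. Up to sign, the two curves in \eqref{eq:match} have traces $\tau(kL)$ and $\tau'(kL')$. Here the entries of $L\in\bC^r$ and $L'\in\bC^{r'}$ are positive integer multiples of complex lengths, and $\mathrm{Re}\,L_i=h\,\ell_{\rho_1}(\gamma_i)$.

Suppose a fixed polynomial $\Phi(\tau,\bar\tau,\tau',\bar\tau')$ vanishes for a dense set of $k\in\cK$. By Lemma~\ref{lem:density}, it vanishes on an infinite arithmetic progression through some $k_0$ in that set. As a function of $k$, it is a sum of exponentials whose moduli grow at the rates $\langle\omega,\mathrm{Re}(L,L')\rangle/2$, where the $\omega\in\bZ^{r+r'}$ have small norm. By Vandermonde, the terms with any given rate sum to zero at $k_0$.

Let $E\subset\bR^r\times\bR^{r'}$ be the annihilator of all differences of two vectors $\omega$ with the same rate. Replace both curves by their twists at $k=k_0$, and keep the names $\tau,\tau'$. A real twist $(y,y')\in E$ multiplies all terms of a given rate by the same factor. Hence
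\begin{equation}\label{eq:real}
\Phi\big(\tau(y),\overline{\tau(y)},\tau'(y'),\overline{\tau'(y')}\big)=0\qquad\text{for all }(y,y')\in E .
\end{equation}

The space $E$ contains the positive vector $\mathrm{Re}(L,L')$. It also projects onto $\bR^r$. Otherwise, Cramer's rule would give a nonzero integral vector of small norm in $E^\perp\cap(\bR^r\times0)$, which the end of Step 2 excludes.

The restrictions to $E$ of Laurent polynomials in the $e^{y_i/2}$ and $e^{y'_j/2}$ form a Laurent polynomial ring $\cR$. It is an integrally closed domain, and its units are monomials. Along a generic ray in $E$, the growth rate of a nonzero element of $\cR$ is the support function of its Newton polytope.

\smallskip
\emph{Step 4: from lengths to traces.} An element with trace $\tau$ and complex length $\ell+\sqrt{-1}\,\theta$ gives numbers $U=2\cosh\ell$ and $V=2\cos\theta$. They are the roots of
\[
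Q(X)=X^2-\tau\bar\tau X+\tau^2+\bar\tau^2-4,
\]
and they satisfy
\begin{equation}\label{eq:UV}
(U+2)(V+2)=(\tau+\bar\tau)^2,\qquad (U-2)(V-2)=(\tau-\bar\tau)^2 .
\end{equation}
Define $Q',U',V'$ from $\tau'$ in the same way. For $k\in\cK$ we have $U=U'$.

Suppose that $V\ne V'$ for at least half of the $k\in\cK$. Apply Step 3 to these $k$, with $\Phi$ the resultant of $Q$ and $Q'$. Near the origin of $E$, the common root must be $U=U'$. Subtracting $Q'$ from $Q$ shows that this root lies in the fraction field of $\cR$. It is integral over $\cR$, so it extends to an element $U\in\cR$. The other roots $V=\tau\bar\tau-U$ and $V'=\tau'\bar\tau'-U$ also lie in $\cR$.

At every point of $E$, one root of $Q$ is in $[-2,2]$. By \eqref{eq:growth}, along a generic ray one of $U,V$ is bounded and the other has growth rate $2\sum|y_i|$. Support functions are continuous, and $E\setminus\{y=0\}$ is connected. So the same root is bounded along all generic rays, and it is a constant $\kappa$.

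If $\kappa\ne\pm2$, then \eqref{eq:UV} gives
\[
\frac{(\tau+\bar\tau)^2}{\kappa+2}-\frac{(\tau-\bar\tau)^2}{\kappa-2}=4 .
\]
The left side splits into two linear factors, which must be units of $\cR$. Then $\tau$ is a combination of two mutually inverse monomials. This is incompatible with the growth rate $2\sum|y_i|$ of $|\tau|^2$. So $\kappa=\pm2$, and since $U>2$ at the origin, $V=\kappa$.

Now $U$ has growth rate $2\sum|y_i|$. So $V'$ is constant, $|\tau'|^2$ has this same growth rate, and the same argument gives $V'=\pm2$. As $V\ne V'$, equation \eqref{eq:UV} shows that $\{\tau^2,\tau'^2\}=\{2+U,2-U\}$. Thus $\tau^2+\tau'^2=4$, and factoring once more gives the same contradiction.

Therefore $Q=Q'$ for at least half of the $k\in\cK$. For those $k$ we have $\tau^2=\tau'^2$ or $\tau^2=\bar\tau'^2$. After possibly replacing $\rho'$ by its complex conjugate, the first equation holds on a dense set.

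\smallskip
\emph{Step 5: conclusion.} Apply Step 3 with $\Phi=\tau^2-\tau'^2$. Since $\cR$ is a domain, $\tau(y)=\pm\tau'(y')$ on $E$, with a fixed sign. By \eqref{eq:growth},
\[
\sum_{i=1}^r2|y_i|=\sum_{j=1}^{r'}m'_j|y'_j|\qquad\text{on }E .
\]
The left side breaks along $r$ distinct hyperplanes, and $r'\le r$. So $r'=r$ and, after relabeling, $m_i'|y_i'|=2|y_i|$. Since $E$ contains a positive vector, $y_i'=2y_i/m_i'$.

Thus the $\gamma_i'$ form a pants decomposition of $S'$. A twist of $\beta$ along $P$ is still standard, so Proposition~\ref{prop:trace} applies to $\rho_1$ and $\rho'$. As $\rho_1$ has the same image as $\rho$, the manifolds $M_\rho$ and $M_{\rho'}$ are isometric.
\end{proof}

\end{document}
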